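\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Condition}[Theorem]{Condition}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\B{\mathcal{B}}
\def\L{\mathcal{L}}
\def\N{\mathcal{N}}
\def\er{\mathcal{E}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}

\begin{document}
\title{Universal Solvers on Arbitrary Banach Spaces\\ from Gaussian Approximation Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that well posed linear equations in arbitrary Banach spaces can be solved with essentially as few applications of the operator as in Hilbert spaces. Let $\L$ be an unknown bijection with condition number at most $\kappa$ between two known normed spaces of dimension $N$. Nothing is assumed about the norms or about the structure of $\L$. From $\mathcal{O}(\kappa\delta^{-4}\ln^7N)$ applications of $\L$ and $\L^*$, a randomized algorithm finds two quadratic norms in which both continuity constants of $\L$ are preserved up to a factor $1+\delta$. Equations $\L u=g$ are then solved to accuracy $\epsilon$, in the original norms, with $\mathcal{O}(\kappa\ln(N/\epsilon))$ applications each. The total is optimal up to powers of $\ln N$, whereas the earlier bounds for general norms grow like a power of $N$. The proof rests on a comparison inequality for the game of approximating a Gaussian vector by a point of a convex body. We also prove that no deterministic algorithm can find such norms with $o(N/\ln N)$ applications, and that every $N$-dimensional normed space carries $\exp(N\operatorname{polylog}N)$ quadratic norms such that each of its contractions is almost a contraction in one of them.
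\end{abstract}

\section{Introduction}
\subsection{Motivations and historical perspectives}
\subsubsection{On universal solvers}
Does well posedness alone make a linear equation easy to solve? Owhadi and Scovel \cite{OS} asked for one scalable method that covers nearly all linear operators. They proposed that its performance should depend on the operator $\L$ only through the continuity constants of $\L$ and $\L^{-1}$ between two Banach spaces. Their gamblet transform achieves this for local operators and suitable hierarchies of measurements, and its complexity has since been improved \cite{SSO,SKO}. These results require the norms to be \emph{quadratic}, so that the spaces are Hilbert spaces. Many stability estimates are not of this kind. Maximum principles, conservation of mass, Schauder estimates and mixed space-time estimates all lead to other norms, and passing to a fixed quadratic norm can multiply the condition number by a power of the number $N$ of unknowns.

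In this paper we remove that requirement. We work in the model of Information Based Complexity \cite{Nem}, where the spaces are known and the cost is the number of applications of $\L$ and $\L^*$. In this model we prove that the continuity constants determine the worst case cost, up to powers of $\ln N$, \emph{for every pair of norms}.

\subsubsection{On iterative methods in Banach spaces}
In Hilbert spaces, Chebyshev iteration on the normal equations uses $\mathcal{O}(\kappa\ln(1/\epsilon))$ applications. This is optimal for deterministic methods \cite{Nem}. Derezi\'nski, Epperly and Meyer \cite{DEM} recently proved that it is also optimal for randomized methods, and that access to the adjoint is necessary.

The closest work outside Hilbert spaces is that of Sherman \cite{Sh1}. He showed that restarting an approximate solver gives exponential convergence in terms of the condition number in any norm, and he obtained $\mathcal{O}(\kappa^2\ln N\ln(1/\epsilon))$ iterations for $\ell_1^N$ and $\ell_\infty^N$. Faster methods are known for games with these particular geometries \cite{Sh2,KOS}. For other norms, restarting still needs an approximate solver. The available ones are Landweber iterations \cite{SLS} and mirror descent, whose rates are governed by the convexity or smoothness of the space or of its dual \cite{SST}. These quantities can be polynomially bad in both at once. For example, $\ell_1^m(\ell_\infty^m)$ and its dual each contain $\ell_1^m$ isometrically. To our knowledge, no bound of the form $N^{o(1)}$ was known for general norms, even for $\kappa=2$ and $\epsilon=1/2$.

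\subsubsection{On norms adapted to an operator}
Johnson and Jones \cite{JJ} proved that each bounded operator on $L^p$ becomes bounded on $L^2$ after a change of density. We refer to \cite{KLW} for extensions to lattices and to families of operators. On a general space, an adapted quadratic norm always exists (use $\|\L u\|_2$ to measure $u$, with $\|\cdot\|_2$ replaced by a quadratic norm), but it depends on all $N^2$ entries of the operator. Algorithms that learn preconditioners, such as \cite{JLM}, instead search a prescribed family, for instance the diagonal matrices. We show that every normed space has a substitute for changes of density: a family of quadratic norms with $N\operatorname{polylog}N$ parameters that can be searched with few applications of $\L$.

\subsubsection{On the role of Gaussian strategies}
In \cite{OS} a quadratic norm determines a Gaussian mixed strategy. Here Gaussian strategies are used to find the norm. Suppose that $\L$ is badly conditioned in the current quadratic norms. We draw Gaussian vectors from its extreme singular subspaces and ask how well they can be approximated by multiples of the two unit balls. Because $\L$ and $\L^{-1}$ are bounded for the true norms, the answers for large and for small singular values must differ in one of the two spaces. The derivative of a single projection onto a convex set detects this difference on average, and it gives a descent direction for the condition number.

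Several ingredients are classical. Descent over changes of basis, by multiplication with matrix exponentials, is used in operator scaling \cite{BFG}. Our functional $F_K$ is an integrated approximation functional of the kind used in real interpolation, and its approximate additivity parallels that of Kalton's indicator of a lattice \cite{Kal}. We differentiate it by the usual Gaussian interpolation formula. The new steps are the comparison inequality of Theorem \ref{thmcomp} and its use to replace the gradient, which has $N^2$ unknown entries, by a direction computed from one random vector.

\subsection{Outline of the paper}
Section \ref{secmain} states the main results. Section \ref{secgame} introduces the approximation game and Section \ref{secalg} the algorithm. Proofs are in Sections \ref{pfgame} to \ref{pfmain}.

\subsection{On the degree of universality of the method}
The operator need not be symmetric, coercive, sparse or local, and the spaces need no basis or multiresolution structure. The constants are absolute, so the results apply to every stable discretization of a well posed problem between Banach spaces, reflexive or not.

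Our bounds count applications of $\L$ and $\L^*$ in exact arithmetic. The remaining work consists of linear algebra, the computation of two John ellipsoids, and $\mathcal{O}(\delta^{-3}\ln^5N)$ derivatives of Euclidean projections onto known convex sets. For an arbitrary norm we do not claim that this work is near-linear in $N$. Unlike \cite{OS}, we do not construct localized bases. The proof uses the invertibility of $\L$, and we make no claim for rectangular systems. The exponents of $\ln N$ and $\delta$ have not been optimized.

\section{Operator inversion on a Banach space}\label{secmain}
\subsection{Setting}
Let $(\B_1,\|\cdot\|_1)$ and $(\B_2,\|\cdot\|_2)$ be known real normed spaces of dimension $N\geq2$. Let $\L:\B_1\to\B_2$ be an unknown linear bijection, and let $C_\L$ and $C_{\L^{-1}}$ be known constants such that
\begin{equation}\label{eqcont}
\|\L u\|_2\leq C_\L\|u\|_1,\qquad \|\L^{-1}g\|_1\leq C_{\L^{-1}}\|g\|_2\qquad(u\in\B_1,\ g\in\B_2).
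\end{equation}
Write $\kappa:=C_\L C_{\L^{-1}}$. A \emph{measurement} is the evaluation of $\L u$ or of $\L^*\phi$ at an adaptively chosen $u\in\B_1$ or $\phi\in\B_2^*$. A norm is \emph{quadratic} if it comes from an inner product. The letters $C$, $c$ and $N_0$ denote positive absolute constants.

\subsection{The universal solver}
\begin{Theorem}\label{thmnorms}
Let $\delta\in(0,1]$. There is a randomized algorithm that makes at most $C\kappa\delta^{-4}\ln^7N$ measurements and returns quadratic norms $|\cdot|_1$ on $\B_1$ and $|\cdot|_2$ on $\B_2$. For every $\L$ satisfying \eqref{eqcont}, with probability at least $1-1/N$,
\begin{equation}\label{eqquad}
|\L u|_2\leq(1+\delta)C_\L|u|_1,\qquad |\L^{-1}g|_1\leq(1+\delta)C_{\L^{-1}}|g|_2\qquad(u\in\B_1,\ g\in\B_2),
\end{equation}
and
\begin{equation}\label{eqdist}
N^{-9}\|\cdot\|_j\leq|\cdot|_j\leq N^9\|\cdot\|_j\qquad(j=1,2).
\end{equation}
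\end{Theorem}

The distortion \eqref{eqdist} enters the cost of an exponentially convergent iteration only through its logarithm. This gives the solver.

\begin{Theorem}\label{thmsolve}
On the event of Theorem \ref{thmnorms}, for every $g\in\B_2$ and $\epsilon\in(0,1)$, at most $(1+\delta)^2\kappa\ln(2N^{18}/\epsilon)+1$ further measurements produce $\tilde u\in\B_1$ with
\[
\|\tilde u-\L^{-1}g\|_1\leq\epsilon\|\L^{-1}g\|_1\quad\text{and}\quad\|\L\tilde u-g\|_2\leq\epsilon\|g\|_2.
\]
In particular, $\mathcal{O}\big(\kappa(\ln^7N+\ln(1/\epsilon))\big)$ measurements suffice in total.
\end{Theorem}

\begin{Remark}
By \cite[Thm.~1.1]{DEM}, for each fixed $\beta<1/4$, no randomized algorithm reaches relative residual $\epsilon$ with probability $5/6$ from fewer than $\beta\kappa\ln(1/\epsilon)$ measurements for all $\kappa$, all $\epsilon$ and all Euclidean systems of condition number at most $\kappa$. So Theorem \ref{thmsolve} is optimal up to powers of $\ln N$.
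\end{Remark}

\begin{Remark}
The hypothesis can be stated without norms. Let $\mathcal{A}$ be a known compact set of invertible matrices, and let $\kappa$ exceed the joint spectral radius of $\{A^{-1}A':A,A'\in\mathcal{A}\}$. By \cite{RS} there is a norm $\|\cdot\|_1$ in which all these matrices have norm at most $\kappa$. With $\|g\|_2:=\max_{A\in\mathcal{A}}\|A^{-1}g\|_1$ we have $\|u\|_1\leq\|Au\|_2\leq\kappa\|u\|_1$ for $A\in\mathcal{A}$. So Theorem \ref{thmsolve} applies to the whole class.
\end{Remark}

\subsection{Pure strategies and finite families of norms}
Randomization cannot be removed from Theorem \ref{thmnorms}.

\begin{Proposition}\label{proppure}
Let $\B_1=\B_2=\ell_\infty^N$, $C_\L=3/2$ and $C_{\L^{-1}}=2$. Suppose that a deterministic algorithm makes $m$ measurements and always returns quadratic norms in which $\L$ has condition number at most $\Lambda$. Then $m+1\geq cN/(\Lambda^4\ln N)$.
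\end{Proposition}

Our last result is a version of the theorem of Johnson and Jones for spaces with no lattice structure. A direct discretization of the set of operators would give an exponent of order at least $N^2$.

\begin{Theorem}\label{thmcover}
Let $\delta\in(0,1]$ and let $N$ be sufficiently large in terms of $\delta$. Every real normed space $\B$ of dimension $N$ carries a family of at most $\exp(C\delta^{-3}N\ln^6N)$ quadratic norms with the following property. Each linear operator $Z:\B\to\B$ has norm at most $(1+\delta)\|Z\|_{\B\to\B}$ in some member of the family.
\end{Theorem}

\section{Gaussian approximation games}\label{secgame}
On $\R^N$, write $|\cdot|$ for the Euclidean norm and $K_0$ for its unit ball. For matrices, $\|\cdot\|$ is the spectral norm and $\|\cdot\|_{\rm tr}$ the trace norm. A \emph{body} is a compact convex set $K=-K$ with non-empty interior. Write $\Pi_K$ for the Euclidean projection onto $K$. It is odd and $1$-Lipschitz, and it is the gradient of the convex function $\frac12(|x|^2-\dist(x,K)^2)$. Hence, almost everywhere, its derivative $\nabla\Pi_K$ exists, is symmetric, and satisfies $0\preceq\nabla\Pi_K\preceq I$.

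Player I draws $\xi\sim\N(0,Q)$, where $Q\succeq0$, and Player II must answer with a point of $K$. The best expected squared error is
\[
\er_K(Q):=\E\,\dist(\xi,K)^2.
\]
We play this game at all scales and define
\begin{equation}\label{eqF}
F_K(Q):=\int_{\R}\big(\er_{e^tK}(Q)-1_{t<0}\tr Q\big)\,dt.
\end{equation}
Write $F_K^\tau(Q)$ for the integral over $[-\tau,\tau]$. One may think of $F_K(Q)/\tr Q$ as the logarithm of the $K$-norm of $\xi$, made insensitive to errors that are small in the Euclidean norm.

\begin{Proposition}\label{propF}
The integral \eqref{eqF} converges, and the following hold, with $r=\tr Q$ and $r'=\tr Q'$.
\begin{enumerate}
\item If $K\subset K'$ then $F_{K'}\leq F_K$. For $\lambda>0$, $F_{\lambda K}(Q)=F_K(Q)-r\ln\lambda$.
\item For $\lambda\in(0,1)$,
\[
0\leq F_K(Q+Q')-F_K(Q)-F_K(Q')\leq r\ln\frac1{1-\lambda}+r'\ln\frac1\lambda.
\]
\item $|F_{K_0}(Q)-\frac12r\ln r|\leq\frac32r$.
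\item If $R^{-1}K_0\subset K\subset RK_0$ then $|F_K(Q)-F_K^\tau(Q)|\leq2R\sqrt r\,e^{-\tau}+R^2r^2e^{-2\tau}$.
\item Let $Q,Q'\succ0$. Draw $t\in[-\tau,\tau]$ and $\vartheta\in[0,1]$ uniformly and independently, and then $\xi\sim\N(0,\vartheta Q+(1-\vartheta)Q')$. The symmetric matrix $J:=1_{t\geq0}I-\nabla\Pi_{e^tK}(\xi)$ satisfies $\|J\|\leq1$ and
\[
F_K^\tau(Q)-F_K^\tau(Q')=2\tau\,\E\tr\big[J(Q-Q')\big].
\]
Consequently $|F_K^\tau(Q)-F_K^\tau(Q')|\leq2\tau\|Q-Q'\|_{\rm tr}$ for all $Q,Q'\succeq0$.
\end{enumerate}
\end{Proposition}

The next theorem is the heart of the paper. It places no restriction on the singular values of $M$. This matters because we shall apply it to the inverse of a badly conditioned matrix.

\begin{Theorem}\label{thmcomp}
Let $K$ be a body and $M$ an invertible matrix. Let $\chi:(0,\infty)\to[0,\infty)$ be nondecreasing and vanish on $(0,1)$. Then
\[
\er_{MK}\big(\chi(MM^\top)\big)\leq\er_K\big(\chi(M^\top M)\big)\quad\text{and}\quad F_{MK}\big(\chi(MM^\top)\big)\leq F_K\big(\chi(M^\top M)\big).
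\]
\end{Theorem}

\section{Learning the quadratic norms}\label{secalg}
\subsection{The potential}
We treat a pair of contractions $A$, $A'$ acting in opposite directions. For Theorem \ref{thmnorms}, $A'$ will be a multiple of $A^{-1}$.

\begin{Condition}\label{condnorm}
We have $N\geq N_0$ and $N^{-1/4}\leq\delta\leq1/10$. The bodies $K_1,K_2$ and the invertible matrices $A,A'$ satisfy
\[
K_0\subset K_1\subset N^{1/2}K_0,\qquad N^{-1/2}K_0\subset K_2\subset K_0,\qquad AK_1\subset K_2,\qquad A'K_2\subset K_1.
\]
\end{Condition}
These inclusions give $\|A\|\leq1$ and $\|A'\|\leq N$. Let $p$ be the least even integer with $p\geq5\delta^{-1}\ln N$, and set
\[
\tau:=20\ln N,\qquad\eta:=\frac{\delta}{48p\tau},\qquad\gamma:=\frac{\delta^2}{7680\,p\tau^2\ln N},\qquad n:=\Big\lceil\frac{6\ln N}\gamma\Big\rceil.
\]
Thus $n=\mathcal{O}(\delta^{-3}\ln^5N)$. If $N_0$ is large enough then $\gamma\geq1/N$ and $n\leq N$.

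\begin{Construction}\label{conspot}
Given invertible matrices $S=(S_1,S_2)$, write $K_0^S:=K_0$ and $K_j^S:=S_j^{-1}K_j$ for $j=1,2$. Define six matrices by
\[
M_{12}:=e^{-3\delta}S_2^{-1}AS_1,\quad M_{21}:=e^{-3\delta}S_1^{-1}A'S_2,\quad M_{j0}:=N^{-8}S_j,\quad M_{0j}:=N^{-8}S_j^{-1}.
\]
Let $\psi_{21}(q):=\ln(1+q^p)$, and let $\psi_{ij}(q):=q^p$ for the other five pairs. Let $\chi_{ij}(q):=q\psi_{ij}'(q)/p$, which is $q^p/(1+q^p)$ or $q^p$. Define
\[
V:=\sum_{i\neq j}\tr\psi_{ij}(M_{ij}^\top M_{ij}),\qquad Q_{ij}^+:=\chi_{ij}(M_{ij}^\top M_{ij}),\qquad Q_{ij}^-:=\chi_{ij}(M_{ij}M_{ij}^\top).
\]
Finally, let $r:=\sum_{i\neq j}\tr Q_{ij}^+$, and for $j=1,2$ let
\[
Q_j^+:=\sum_{i\neq j}Q_{ji}^+,\qquad Q_j^-:=\sum_{i\neq j}Q_{ij}^-.
\]
\end{Construction}
By Condition \ref{condnorm},
\begin{equation}\label{eqtheta}
M_{ij}K_i^S\subset\theta_{ij}K_j^S,\qquad\theta_{12}=\theta_{21}:=e^{-3\delta},\qquad\theta_{j0}=\theta_{0j}:=N^{-15/2}.
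\end{equation}
The four terms of $V$ involving the index $0$ keep $S_1$ and $S_2$ polynomially conditioned. The logarithm in $\psi_{21}$ keeps $\chi_{21}$ bounded, so that $Q_{21}^\pm$ can be sampled without inverting $A$.

\subsection{The algorithm}
We use approximations $\hat Q_j^\pm$ of $Q_j^\pm$, depending on the current $S$, that satisfy
\begin{equation}\label{eqhat}
\hat Q_j^\pm\succeq N^{-12}I,\qquad\text{and}\qquad\|\hat Q_j^\pm-Q_j^\pm\|_{\rm tr}\leq N^{-9}\ \text{ whenever }V\leq N^4.
\end{equation}

\begin{algorithm}[ht]
\caption{Computation of adapted quadratic norms.}\label{alg}
\begin{algorithmic}[1]
\STATE $S_1=S_2=I$
\FOR{$k=1$ to $n$}
\STATE Draw $j\in\{1,2\}$, $t\in[-\tau,\tau]$, $\vartheta\in[0,1]$ uniformly and independently
\STATE\label{linesample} Draw $\xi\sim\N\big(0,\vartheta\hat Q_j^++(1-\vartheta)\hat Q_j^-\big)$
\STATE $J=1_{t\geq0}I-\nabla\Pi_{e^tK_j^S}(\xi)$
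\STATE $S_j\leftarrow S_j\exp(-\eta J)$
\ENDFOR
\STATE Return the norms $|x|_j=|S_j^{-1}x|$, $j=1,2$
\end{algorithmic}
\end{algorithm}

Only Line \ref{linesample} involves $A$ and $A'$.

\begin{Theorem}\label{thmdescent}
Assume Condition \ref{condnorm} and \eqref{eqhat}. With probability at least $1-1/N$, we have $V\leq N^4$ throughout Algorithm \ref{alg}, and at the end $\|M_{ij}\|\leq1$ for all six pairs.
\end{Theorem}

\begin{Proposition}\label{propsample}
Assume Condition \ref{condnorm} with $A'=\kappa^{-1}A^{-1}$ and $1\leq\kappa\leq N$. Then Line \ref{linesample} can be carried out, for some $\hat Q_j^\pm$ satisfying \eqref{eqhat}, with $\mathcal{O}(\kappa\delta^{-1}\ln^2N)$ applications of $A$ and $A^\top$.
\end{Proposition}

\begin{Example}
Let $K_1$ and $K_2$ be cubes. The derivative of the projection onto a box is a diagonal matrix with entries in $\{0,1\}$. Hence $S_1$ and $S_2$ remain diagonal, the algorithm computes a change of density, and it uses $\mathcal{O}(N)$ arithmetic operations per measurement. For general bodies the matrices $J$ need not commute.
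\end{Example}

\section{Proofs of the results of Section \ref{secgame}}\label{pfgame}
\subsection{Proof of Proposition \ref{propF}}
Suppose that $R^{-1}K_0\subset K\subset RK_0$. For $a>0$ we have $(|x|-a)_+^2\geq|x|^2-2a|x|$ and $(|x|-a)_+\leq|x|^2/(4a)$. Since $\E|\xi|\leq\sqrt r$ and $\E|\xi|^4\leq3r^2$, it follows that
\[
0\leq r-\er_{e^tK}(Q)\leq2Re^t\sqrt r,\qquad0\leq\er_{e^tK}(Q)\leq R^2e^{-2t}r^2.
\]
Integrating over $t<-\tau$ and $t>\tau$ proves convergence and Item 4. Item 1 follows from the definition and a translation of $t$.

For Item 2, let $\xi\sim\N(0,Q)$ and $\xi'\sim\N(0,Q')$ be independent. We claim that
\begin{equation}\label{eqadd}
\er_K(Q)+\er_K(Q')\leq\er_K(Q+Q')\leq\er_{(1-\lambda)K}(Q)+\er_{\lambda K}(Q').
\end{equation}
For the upper bound, approximate $\xi+\xi'$ by $\Pi_{(1-\lambda)K}(\xi)+\Pi_{\lambda K}(\xi')\in K$. The two errors are independent and centered, so their second moments add. For the lower bound, let $y=\Pi_K(\xi+\xi')$ and $z=\xi+\xi'-y$. Since $\E z=0$, the variables $\E[z|\xi]$ and $\E[z|\xi']$ are the projections of $z$ onto two orthogonal subspaces of $L^2$. Hence
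\[
\E|z|^2\geq\E\big|\E[z|\xi]\big|^2+\E\big|\E[z|\xi']\big|^2.
\]
Now $\E[z|\xi]=\xi-\E[y|\xi]$, and $\E[y|\xi]\in K$ by convexity. The same holds for $\xi'$, which proves \eqref{eqadd}. Apply \eqref{eqadd} to $e^tK$, integrate, and use Item 1.

For Item 3, direct integration gives $F_{K_0}(Q)=\frac12\E[W\ln W]-\frac32r$ with $W=|\xi|^2$. By Jensen's inequality, $r\ln r\leq\E[W\ln W]\leq r\ln(\E W^2/r)\leq r\ln(3r)$.

For Item 5, the function $f=\dist(\cdot,K)^2$ has a Lipschitz gradient, and $\nabla^2f=2(I-\nabla\Pi_K)$ almost everywhere. Let $\xi_\vartheta\sim\N(0,\vartheta Q+(1-\vartheta)Q')$. Differentiating the Gaussian density and integrating by parts twice gives
\[
\frac d{d\vartheta}\E f(\xi_\vartheta)=\E\tr\big[(I-\nabla\Pi_K(\xi_\vartheta))(Q-Q')\big].
\]
Replace $K$ by $e^tK$, subtract $1_{t<0}\tr(Q-Q')$, and integrate over $\vartheta$ and $t$. The Lipschitz bound extends to singular covariances by continuity.\qed

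\subsection{Proof of Theorem \ref{thmcomp}}
The second inequality follows from the first, applied to $e^tK$, because the two covariances have the same trace. By the singular value decomposition and the rotation invariance of $\er$, we may assume that $M=\operatorname{diag}(\sigma_a)$ with $\sigma_a>0$. Both covariances then equal $Q=\operatorname{diag}(\chi(\sigma_a^2))$. Write $M=e^HD$, where
\[
H=\operatorname{diag}(h_a),\quad h_a=\ln\max(\sigma_a,1),\qquad D=\operatorname{diag}(\min(\sigma_a,1)).
\]
A vector $\xi\sim\N(0,Q)$ vanishes in the coordinates where $\sigma_a<1$, so $D\xi=\xi$. Since $\|D\|\leq1$, we get $\dist(\xi,DK)=\dist(D\xi,DK)\leq\dist(\xi,K)$.

It remains to prove that $\er_{e^HK'}(Q)\leq\er_{K'}(Q)$ for every body $K'$. By continuity it suffices to do so with $Q$ replaced by $\operatorname{diag}(\lambda_a)$, where $\lambda_a=\chi(\sigma_a^2)+\varepsilon$ and $\varepsilon>0$. Both $h_a$ and $\lambda_a$ are nondecreasing in $\sigma_a$, so
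\begin{equation}\label{eqorder}
h_a\geq0,\qquad(h_a-h_b)(\lambda_a-\lambda_b)\geq0.
\end{equation}
Let
\[
\phi(s):=\E\min_{z\in K'}|\xi-e^{sH}z|^2.
\]
Fix $s$, and write $y=\Pi_{e^{sH}K'}(\xi)$ and $P=\nabla\Pi_{e^{sH}K'}(\xi)$. The minimizer is unique, so the minimum is differentiable in $s$, with derivative $-2(\xi-y)^\top Hy$. This is bounded by $2\|H\||\xi|^2$, and therefore
\[
\phi'(s)=-2\sum_ah_a\big(\E[\xi_ay_a]-\E[y_a^2]\big).
\]
Gaussian integration by parts gives $\E[\xi_ay_a]=\lambda_a\E P_{aa}$. Since $K'$ is symmetric, $y_a$ is centered, and the Gaussian Poincar\'e inequality gives $\E[y_a^2]\leq\sum_b\lambda_b\E P_{ab}^2$. By \eqref{eqorder} and the symmetry of $P$,
\[
\sum_{a,b}h_a(\lambda_a-\lambda_b)P_{ab}^2=\frac12\sum_{a,b}(h_a-h_b)(\lambda_a-\lambda_b)P_{ab}^2\geq0.
\]
Combining these facts,
\[
-\frac12\phi'(s)\geq\E\sum_ah_a\lambda_a\Big(P_{aa}-\sum_bP_{ab}^2\Big)=\E\sum_ah_a\lambda_a(P-P^2)_{aa}\geq0,
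\]
because $0\preceq P\preceq I$. Hence $\phi(1)\leq\phi(0)$.\qed

\section{Proofs of the results of Section \ref{secalg}}
We assume Condition \ref{condnorm} throughout, and we enlarge $N_0$ when necessary.

\subsection{A priori bounds}
Suppose that $V\leq N^4$. The five matrices other than $M_{21}$ then have norm at most $N^{2/p}\leq2$. Hence $\|S_j^{\pm1}\|\leq2N^8$, and
\begin{equation}\label{eqapriori}
N^{-9}K_0\subset K_j^S\subset N^9K_0,\qquad\|M_{21}\|\leq N^{18}.
\end{equation}
We have $\chi_{ij}\leq\psi_{ij}$, with equality except for the pair $21$. The inequality $\ln(1+x)\leq x$ gives $\psi_{21}\leq\chi_{21}(1+\psi_{21})$, and $\psi_{21}\leq1+36p\ln N$ on the spectrum of $M_{21}^\top M_{21}$. Therefore
\begin{equation}\label{eqrV}
r\leq V\leq40\,p\,r\ln N.
\end{equation}

\subsection{The descent direction}
\begin{Lemma}\label{lemgap}
If $V\leq N^4$ then the pair $(j,J)$ drawn in a step of Algorithm \ref{alg} satisfies
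\[
\E\tr\big[J(Q_j^+-Q_j^-)\big]\geq\frac{\delta r}{4\tau}-N^{-8}.
\]
\end{Lemma}
\begin{proof}
Define $\tilde Q_{ij}^\pm$ and $\tilde Q_j^\pm$ as in Construction \ref{conspot}, with $\chi_{ij}(q)$ replaced by $\chi_{ij}(q)1_{q\geq e^{-2\delta}}$. The discarded eigenvalues are at most $e^{-2p\delta}\leq N^{-10}$. The retained ones are at least $\frac12e^{-2p\delta}\geq N^{-11}$. So the numbers $r_{ij}:=\tr\tilde Q_{ij}^+=\tr\tilde Q_{ij}^-$ satisfy
\[
r_{ij}\in\{0\}\cup[N^{-11},N^4],\qquad\sum_{i\neq j}r_{ij}\geq r-6N^{-9}.
\]
Write $F_j:=F_{K_j^S}$ for $j=0,1,2$. We use three estimates.

First, apply Theorem \ref{thmcomp} to $M=e^\delta M_{ij}$ and $K=K_i^S$. By \eqref{eqtheta} we have $MK\subset e^\delta\theta_{ij}K_j^S$, so Item 1 of Proposition \ref{propF} gives
\begin{equation}\label{eqedge}
F_i(\tilde Q_{ij}^+)-F_j(\tilde Q_{ij}^-)\geq r_{ij}\ln\frac{e^{-\delta}}{\theta_{ij}}.
\end{equation}
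The logarithm equals $2\delta$ for the pairs $12$ and $21$, and $\frac{15}2\ln N-\delta$ for the other four.

Second, use Item 2 with $\lambda=1-e^{-\delta}\geq1/N$. For $\{j,j'\}=\{1,2\}$,
\begin{equation}\label{eqvertex}
\begin{aligned}
F_j(\tilde Q_j^+)&\geq F_j(\tilde Q_{jj'}^+)+F_j(\tilde Q_{j0}^+),\\
F_j(\tilde Q_j^-)&\leq F_j(\tilde Q_{j'j}^-)+F_j(\tilde Q_{0j}^-)+\delta r_{j'j}+r_{0j}\ln N.
\end{aligned}
\end{equation}

Third, Item 3 and the range of $r_{ij}$ give
\begin{equation}\label{eqball}
|F_0(\tilde Q_{ij}^\pm)|\leq6r_{ij}\ln N.
\end{equation}

Sum \eqref{eqedge} over the six pairs. Combine the terms in $F_1$ and $F_2$ using \eqref{eqvertex}, and bound the four terms in $F_0$ using \eqref{eqball}. This yields
\begin{align*}
\sum_{j=1}^2\big(F_j(\tilde Q_j^+)-F_j(\tilde Q_j^-)\big)
&\geq\delta(r_{12}+r_{21})+\big(\tfrac12\ln N-\delta\big)\sum_{j=1}^2(r_{j0}+r_{0j})\\
&\geq\delta r-6N^{-9}.
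\end{align*}

We now pass to the quantities used by the algorithm. By Item 4 and \eqref{eqapriori}, replacing $F_j$ by $F_j^\tau$ changes each of the four terms on the left by at most $3N^{-9}$. Since $\|\hat Q_j^\pm-\tilde Q_j^\pm\|_{\rm tr}\leq3N^{-9}$, Item 5 shows that replacing $\tilde Q_j^\pm$ by $\hat Q_j^\pm$ changes each by at most $6\tau N^{-9}$. As $j$ is uniform, Item 5 also gives
\[
\E\tr\big[J(\hat Q_j^+-\hat Q_j^-)\big]=\frac1{4\tau}\sum_{j=1}^2\big(F_j^\tau(\hat Q_j^+)-F_j^\tau(\hat Q_j^-)\big)\geq\frac{\delta r}{4\tau}-7N^{-9}.
\]
Replacing $\hat Q_j^\pm$ by $Q_j^\pm$ on the left costs at most $2N^{-9}$.
\end{proof}

\subsection{The second order term}
\begin{Lemma}\label{lemsmooth}
Let $(\psi,\chi)$ be one of the pairs $(\psi_{ij},\chi_{ij})$. Let $M$ be invertible and let $J$ be symmetric with $\|J\|\leq1$. For $|s|\leq1/(4p)$, the function $f(s):=\tr\psi(M^\top e^{2sJ}M)$ satisfies
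\[
f(s)\leq f(0)+2ps\tr\big[J\chi(MM^\top)\big]+12p^2s^2\tr\chi(MM^\top).
\]
\end{Lemma}
\begin{proof}
The function $\chi$ is increasing and satisfies $q\chi'(q)\leq p\chi(q)$. We may assume that $M=\operatorname{diag}(\sqrt{q_a})$, and we write $\chi_a=\chi(q_a)$. At $s=0$ the first two derivatives of $M^\top e^{2sJ}M$ are $2MJM$ and $4MJ^2M$. Hence $f'(0)=2p\sum_a\chi_aJ_{aa}$. The Daleckii--Krein formula \cite[Ch.~V]{Bha} gives
\[
f''(0)=4p\sum_a\chi_a(J^2)_{aa}+4\sum_{a,b}q_aq_b\frac{\psi'(q_a)-\psi'(q_b)}{q_a-q_b}J_{ab}^2,
\]
where the quotient is $\psi''(q_a)$ if $q_a=q_b$. For $q_a>q_b$, the mean value theorem gives some $q\in(q_b,q_a)$ such that
\[
q_aq_b\frac{\psi'(q_a)-\psi'(q_b)}{q_a-q_b}=p\,\frac{q_b\chi_a-q_a\chi_b}{q_a-q_b}\leq pq_b\frac{\chi_a-\chi_b}{q_a-q_b}\leq pq\chi'(q)\leq p^2\chi_a.
\]
So the left side is at most $p^2(\chi_a+\chi_b)$ in all cases. Since $\sum_bJ_{ab}^2=(J^2)_{aa}\leq1$, we obtain $f''(0)\leq12p^2\tr\chi(MM^\top)$.

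Apply this bound with $e^{sJ}M$ in place of $M$. The singular values change by a factor at most $e^{|s|}$, so the trace changes by a factor at most $e^{2p|s|}\leq2$. Thus $f''(s)\leq24p^2\tr\chi(MM^\top)$, and Taylor's formula concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmdescent}}
Write $V_k$ for the value of $V$ after $k$ steps. Initially $\|M_{21}\|\leq N$ and the other five norms are at most $1$. Hence $V_0\leq5N+N(1+2p\ln N)\leq N^2$.

A step with index $j$ replaces $M_{ji}$ by $M_{ji}e^{-\eta J}$ and $M_{ij}$ by $e^{\eta J}M_{ij}$, for $i\neq j$. It leaves the other two matrices unchanged. Apply Lemma \ref{lemsmooth} to $M_{ji}^\top$ with $s=-\eta$ and to $M_{ij}$ with $s=\eta$. This gives
\[
V_{k+1}\leq V_k-2p\eta\tr\big[J(Q_j^+-Q_j^-)\big]+12p^2\eta^2r.
\]
Write $\E_k$ for the expectation conditional on the first $k$ steps. If $V_k\leq N^4$, then Lemma \ref{lemgap}, the choice of $\eta$, and \eqref{eqrV} yield
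\begin{equation}\label{eqdrift}
\E_kV_{k+1}\leq V_k-\frac{\delta^2}{192\tau^2}r+N^{-8}\leq(1-\gamma)V_k+N^{-8}.
\end{equation}

Let $\nu$ be the first $k$ with $V_k>N^4$. By \eqref{eqdrift}, $\E V_{\min(n,\nu)}\leq N^2+nN^{-8}$, so $\mathbb{P}(\nu\leq n)\leq2N^{-2}$. The numbers $a_k:=\E[V_k1_{\nu>k}]$ satisfy $a_{k+1}\leq(1-\gamma)a_k+N^{-8}$. Hence
\[
a_n\leq e^{-\gamma n}N^2+N^{-8}/\gamma\leq2N^{-4}.
\]
By Markov's inequality, $\nu>n$ and $V_n\leq1/2$ with probability at least $1-2N^{-2}-4N^{-4}\geq1-1/N$. Each $\psi_{ij}$ is positive and increasing with $\psi_{ij}(1)>1/2$. So $V_n\leq1/2$ forces $\|M_{ij}\|\leq1$.\qed

\subsection{Proof of Proposition \ref{propsample}}
Write $M=M_{12}$, $\kappa'=e^{6\delta}\kappa$ and $h(x)=(1+(\kappa'x)^{2p})^{-1/2}$. Since $M_{21}=(\kappa'M)^{-1}$,
\[
Q_{21}^+=h\big(\sqrt{MM^\top}\big)^2,\qquad Q_{21}^-=h\big(\sqrt{M^\top M}\big)^2.
\]
We approximate $h$ by a polynomial. Let $w$ be complex with $|\operatorname{Im}w|\leq1/(4p)$. If $|w|\leq1/2$ then $|w^{2p}|\leq1/4$. Otherwise $w$ makes an angle at most $\pi/(4p)$ with the real axis, so $\operatorname{Re}w^{2p}\geq0$. In both cases $\operatorname{Re}(1+w^{2p})\geq3/4$. Therefore $x\mapsto h(2x)$ is analytic and bounded by $2$ in the strip $|\operatorname{Im}x|\leq1/(8p\kappa')$.

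This strip contains the Bernstein ellipse of $[-1,1]$ with parameter $\varrho=1+1/(8p\kappa')$. By Bernstein's theorem \cite[Thm.~8.2]{Tre}, truncating the Chebyshev series at degree $m$ gives a uniform error at most $4\varrho^{-m}/(\varrho-1)$. Since $h$ is even, there is an even polynomial $\hat h$ of degree $\mathcal{O}(p\kappa\ln N)$ with $|\hat h-h|\leq N^{-11}$ on $[-2,2]$.

Let $\zeta$ be a standard Gaussian vector. The vectors $\hat h(\sqrt{MM^\top})\zeta$ and $\hat h(\sqrt{M^\top M})\zeta$ are computed with $\mathcal{O}(p\kappa\ln N)$ applications of $A$ and $A^\top$. If $V\leq N^4$ then $\|M\|\leq2$, and their covariances are within $3N^{-10}$ of $Q_{21}^\pm$ in trace norm. The covariances $Q_{12}^\pm$ are sampled exactly by $(M^\top M)^{p/2}\zeta$ and $(MM^\top)^{p/2}\zeta$, with $p$ applications each. The remaining ones do not involve $A$.

Let $\xi^\pm$ be the sum of independent samples for the two terms of $Q_j^\pm$ and of an independent noise $N^{-6}\zeta$. Their covariances $\hat Q_j^\pm$ satisfy \eqref{eqhat}. Take $\xi=\sqrt\vartheta\,\xi^++\sqrt{1-\vartheta}\,\xi^-$, with $\xi^+$ and $\xi^-$ independent.\qed

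\section{Proofs of the results of Section \ref{secmain}}\label{pfmain}
\subsection{Proof of Theorem \ref{thmnorms}}
Divide the norm of $\B_2$ by $C_\L$, so that $C_\L=1$ and $C_{\L^{-1}}=\kappa$. This scaling is undone at the end. By John's theorem \cite{John}, every body lies between an ellipsoid and its dilate by $\sqrt N$. So we can choose coordinates in which the unit balls $K_1$ and $K_2$ are positioned as in Condition \ref{condnorm}. Let $A$ be the matrix of $\L$ and let $A'=\kappa^{-1}A^{-1}$. Then $AK_1\subset K_2$ and $A'K_2\subset K_1$.

Put $\delta'=\delta/10$. It suffices to find $S_1,S_2$ such that
\begin{equation}\label{eqgoal}
\|S_2^{-1}AS_1\|\leq e^{3\delta'},\qquad\|S_1^{-1}A^{-1}S_2\|\leq e^{3\delta'}\kappa,\qquad\|S_j^{\pm1}\|\leq N^8.
\end{equation}
Indeed, the norms $|x|_j=|S_j^{-1}x|$ then satisfy \eqref{eqquad} and \eqref{eqdist}.

If $N\geq\max(N_0,\kappa\delta'^{-4})$, run Algorithm \ref{alg} with parameter $\delta'$. Theorem \ref{thmdescent} gives \eqref{eqgoal} with probability at least $1-1/N$. By Proposition \ref{propsample}, the number of measurements is
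\[
n\cdot\mathcal{O}(\kappa\delta^{-1}\ln^2N)=\mathcal{O}(\kappa\delta^{-4}\ln^7N).
\]
Otherwise the budget allows us to read $A$ with $N$ measurements. Write its singular value decomposition as $A=U\Sigma W^\top$. The singular values lie in $[(N\kappa)^{-1},1]$. Then $S_1=I$ and $S_2=U\min(I,\kappa\Sigma)$ satisfy \eqref{eqgoal}.\qed

\subsection{Proof of Theorem \ref{thmsolve}}
In orthonormal coordinates for $|\cdot|_1$ and $|\cdot|_2$, the equation reads $Bx=b$. The singular values of $B$ lie in a known interval $[\alpha,\tilde\kappa\alpha]$, where $\tilde\kappa=(1+\delta)^2\kappa$. Let $q_k$ be the Chebyshev polynomial of degree $k$ for $[\alpha^2,\tilde\kappa^2\alpha^2]$, normalized by $q_k(0)=1$. On this interval
\[
|q_k|\leq2\Big(\frac{\tilde\kappa-1}{\tilde\kappa+1}\Big)^k\leq2e^{-2k/\tilde\kappa}.
\]
The vector $x_k=(I-q_k(B^\top B))x$ is a polynomial of degree $k-1$ in $B^\top B$ applied to $B^\top b$, so it is computed with $2k-1$ measurements. Its error is $q_k(B^\top B)x$ and its residual is $q_k(BB^\top)b$. For $k=\lceil\frac{\tilde\kappa}2\ln(2N^{18}/\epsilon)\rceil$, both have relative size at most $\epsilon N^{-18}$ in the quadratic norms. We conclude using \eqref{eqdist}.\qed

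\subsection{Proof of Proposition \ref{proppure}}
We may assume that $m\leq N/2$. Run the algorithm on the identity. Let $|x|_1^2=x^\top Gx$ be the first norm it returns, and let $P$ be the orthogonal projection onto the orthogonal complement of all queried vectors.

Take $u,v\in\operatorname{Im}P$ with $\|u\|_{\ell_\infty}=\|v\|_{\ell_1}=1$. The operator $\L=I+\frac12uv^\top$ satisfies \eqref{eqcont} and gives the same answers as the identity. So both have condition number at most $\Lambda$ from $|\cdot|_1$ to $|\cdot|_2$, and $\L$ has condition number at most $\Lambda^2$ from $|\cdot|_1$ to itself. Since $1$ is an eigenvalue of $\L$, its norm there is at most $\Lambda^2$, and that of $uv^\top$ is at most $4\Lambda^2$. By homogeneity,
\[
(u^\top Gu)(v^\top G^{-1}v)\leq16\Lambda^4\|u\|_{\ell_\infty}^2\|v\|_{\ell_1}^2\qquad(u,v\in\operatorname{Im}P).
\]
Take $u=P\zeta$, with $\zeta$ standard Gaussian, and $v=Pe_a$. Average over $\zeta$ and sum over $a$. We have $\E\|P\zeta\|_{\ell_\infty}^2\leq C\ln N$ and
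\[
\sum_a\|Pe_a\|_{\ell_1}^2\leq\sum_a\big(1+\sqrt N|(I-P)e_a|\big)^2\leq2N(1+m).
\]
The Cauchy--Schwarz inequality then gives
\[
N^2/4\leq(\tr P)^2\leq\tr(PG)\tr(PG^{-1})\leq C\Lambda^4N(1+m)\ln N.
\]
This is the claim.\qed

\subsection{Proof of Theorem \ref{thmcover}}
Put $\delta'=\delta/10$. Position the unit ball $K_1$ of $\B$ as in Condition \ref{condnorm}, and let $K_2=N^{-1/2}K_1$. For an invertible contraction $Z$ of $\B$, the matrices $A=N^{-1/2}Z$ and $A'=N^{1/2}I$ satisfy that condition. Run Algorithm \ref{alg} with parameter $\delta'$ and $\hat Q_j^\pm=Q_j^\pm+N^{-12}I$. On the event of Theorem \ref{thmdescent},
\begin{equation}\label{eqserve}
\|S_1^{-1}ZS_1\|=e^{6\delta'}\|M_{21}M_{12}\|\leq e^{6\delta'},\qquad\|S_1^{\pm1}\|\leq N^8.
\end{equation}

The output is a function of the $n$ triples $(j,t,\xi)$, and this function does not depend on $Z$. Define a \emph{blind run} by drawing each $\xi$ from $\N(0,N^5I)$ instead. While $V\leq N^4$, the covariance in Line \ref{linesample} lies between $N^{-12}I$ and $N^5I$. So the conditional density of $\xi$ is at most $N^{9N}$ times the blind one. It follows that a blind run satisfies \eqref{eqserve} with probability at least $\frac12N^{-9Nn}$. Among $2N^{9Nn+3}$ independent blind runs, at least one satisfies \eqref{eqserve}, except with probability $\exp(-N^3)$.

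The contractions of $\B$ have a $\delta'N^{-18}$-net, in the operator norm of $\B$, that consists of invertible contractions. By comparison of volumes its cardinality can be taken at most $(CN^{18}/\delta')^{N^2}$, which is less than $\exp(N^3)$ for large $N$. By the union bound, some outcome of the blind runs satisfies \eqref{eqserve} for every point of the net.

Take the norms $|S_1^{-1}\cdot|$ from this outcome that have $\|S_1^{\pm1}\|\leq N^8$. In each of them, the norm of an operator is at most $N^{17}$ times its norm on $\B$. Hence every contraction has norm at most $e^{6\delta'}+\delta'\leq1+\delta$ in one of them, and the general case follows by scaling. The logarithm of the size of the family is $\mathcal{O}(nN\ln N)=\mathcal{O}(\delta^{-3}N\ln^6N)$.\qed

\end{document}
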